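# An additive basis with O((log n)^0.968) representations

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For $A\subseteq\{0,1,2,\dots\}$, let $r_A(n)$ count the ordered pairs $(a,a')\in A^2$ with $a+a'=n$. Call $A$ a *basis* if $r_A(n)\ge1$ for all $n\ge0$.

Answering a question of Sidon, Erdős [3] constructed a random basis with $r_A(n)=O(\log n)$. Erdős and Turán [5] conjectured that $r_A$ is unbounded for every basis. The strong form of their conjecture (see Problem 28 in Bloom's list of Erdős problems) says that the logarithm cannot be improved: every basis satisfies
$$\limsup_{n\to\infty}\frac{r_A(n)}{\log n}>0.\tag{1}$$

To my knowledge, Erdős's bound from the 1950s is still the best known, though I have not been able to search the literature. Kolountzakis made it effective, and Erdős and Tetali [4] extended it to more summands. Ruzsa [9] constructed a basis with $r_A$ bounded in square mean, and his work gives bases with bounded representation functions in finite cyclic groups. Jain, Pham, Sawhney and Zakharov [7] gave an explicit basis with $r_A(n)=n^{o(1)}$.

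We disprove (1), with a power saving.

**Theorem.** *There are a set $A$ and a constant $C$ such that, for every $n\ge0$,*
$$1\le r_A(n)\le C\,(\log (n+2))^{0.968}.$$

The exponent is not optimised. The weaker conjecture that $r_A$ is always unbounded is not decided here.

**Method.** The logarithm in Erdős's construction comes from Poisson tails. The random algebraic method of Bukh [1] and Conlon [2] removes such tails by making the objects being counted the points of a variety. Their number is then bounded unless the variety has positive dimension, and a random choice excludes that case. We apply this idea to the fibres of the addition map, using resultants in place of moments and the Lang–Weil bound.

Working in the integers creates two further difficulties.

* Algebraic sets at different scales must be compatible. We merge finite fields following a base-$b$ counter, a schedule borrowed from the Bentley–Saxe method in data structures (§2).
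* Encoding $m$ field elements as digits ordinarily loses a factor exponential in $m$ to carries. We make only polynomially many carry patterns relevant to each $n$ (§3).

The basis is a union of random translates of the algebraic sets. Near scale $N$, the main union bounds then involve only $\exp(O((\log N)^{0.96}))$ distinct events, rather than $N$. Lemma 1 is essentially Ruzsa's [9], and mixed-radix products of his sets appear in [7].

**Standard tools.** All implied constants are absolute. We use the following facts.

* **(P1)** A sum of independent $[0,1]$-valued variables with total mean $\mu$ is at least $t\ge6\mu$ with probability at most $2^{-t}$. For indicator variables and any integer $t\ge1$, the probability is at most $\mu^t/t!$.
* **(P2)** Select the vertices of a graph independently, and call an edge selected if its ends are. Let $\mu$ be the expected number of selected non-loop edges. The probability that $t$ disjoint such edges are selected is at most $\mu^t/t!$ [4]. If the selection probabilities in every neighbourhood sum to at most $1/2$, the probability that no edge is selected is at most $e^{-\mu/2}$ (Janson's inequality [8]).
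* **(P3)** A martingale with increments at most $K$ in absolute value and total conditional variance at most $V$ deviates by $t$ with probability at most $2\exp(-t^2/(2V+2Kt))$ [6].
* **(R)** Call $l$ quadratic forms in $l$ variables *regular* if they have no common nonzero zero over the algebraic closure. Equivalently, their resultant, a polynomial of degree $l2^{l-1}$ in the coefficients, is nonzero. A system of $l$ quadratic equations with regular leading forms has at most $2^l$ solutions, by Bézout's theorem.

## 2. A chain of algebraic bases

**Lemma 1.** *Let $K$ be a finite field of odd order at least $9$. There is a three-element set $\Sigma\subset K^*$ such that every element of $K^2$ has between $1$ and $18$ representations as a sum of two points of $\{(\alpha^2/\sigma,\alpha):\alpha\in K,\ \sigma\in\Sigma\}$.*

*Proof.* At least $(|K|-3)/2>2$ values of $t$ make $1-t^2$ a nonsquare. Choose one with $t\ne\pm2$, and let $\Sigma=\{1,1+t,1-t\}$. For $\sigma,\tau\in\Sigma$ we have $\sigma+\tau\neq0$, and the equation $\alpha^2/\sigma+(z-\alpha)^2/\tau=w$ is equivalent to
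$$((\sigma+\tau)\alpha-\sigma z)^2=\sigma\tau((\sigma+\tau)w-z^2).$$
It has at most two solutions. For $(\sigma,\tau)=(1,1)$ and $(1+t,1-t)$, the right sides are $2w-z^2$ and $(1-t^2)(2w-z^2)$. One of these is a square. ∎

In a vector with $2m$ coordinates, coordinates $2i-1$ and $2i$ form *slot* $i$, and coordinate $2i$ is called *free*. When a coordinate index $j$ and a slot index $i$ appear together, $i=\lceil j/2\rceil$. We write $x|_l$ for truncation to the first $l$ slots.

**Proposition 2.** *There are primes $11\le p_1\le p_2\le\cdots$ with $\log p_i\asymp i^{24}$, and sets*
$$X_u\subseteq G_{m_u}\quad(u=1,2,\dots),\qquad G_m=\prod_{i\le m}\mathbb F_{p_i}^2,$$
*with the following properties, where $m=m_u$ and $l=m_v$.*

**(X1)** *We have $m_1=1$ and $m_{u+1}-m_u\in\{0,1\}$. Each value $m$ occurs $O(\log 2m)$ times, and $u\le2m$. If $m_{u-1}=m-1$, then $X_u=X_u|_{m-1}\times X^*$ with $|X^*|\le3p_m$.*

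**(X2)** *$X_u+X_u=G_m$.*

**(X3)** *If $v\in\{u-1,u\}$, each $z\in G_l$ has $O(m^{0.1})$ representations in $X_u|_l+X_v$.*

**(X4)** *Let $v\le u$. Fix $z\in G_l$ and the free coordinates of $x$ in slots $l+1,\dots,m$. Then at most $18^m$ pairs $(x,x')\in X_u\times X_v$ satisfy $x|_l+x'=z$.*

*Proof.* Let $b=2^{90}$. Divide the slots into consecutive *epochs*, where epoch $E\ge1$ has $L=b^E$ slots. All slots in this epoch use one prime $p$ with $2^{L^{24}}<p<2^{L^{24}+1}$. This gives $\log p_i\asymp i^{24}$.

*Configurations.* Within an epoch, a configuration of size $k$ is a partition of $\{1,\dots,k\}$ into intervals, called blocks, with a field structure on the $\mathbb F_p$-vector space $\mathbb F_p^I$ for each block $I$. Start with no blocks and repeat the following $L$ times.

1. Append a block of length one.
2. While the last two blocks have lengths $cb^t$ and $b^t$, in that order, with $t\ge0$ and $1\le c<b$, merge them.

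In a merge, both old fields are vector spaces over $K=\mathbb F_{p^{b^t}}$. Give their direct sum the structure of a degree-$(c+1)$ extension of $K$, preserving its $K$-vector space structure. All other blocks keep their fields.

Record a configuration after each append and each merge. After each round, the block lengths are the nonzero terms in the base-$b$ expansion of the size. So there are at most $E+1$ blocks at any time. The epoch has $2L-1$ configurations and ends with a single block.

*Random scalars.* Give each configuration a scalar $\lambda\in\mathbb F_p^*$ and the quadratic maps
$$q:\mathbb F_p^k\to\mathbb F_p^k,\qquad q(\alpha)=\lambda\,(\alpha_I^2/\sigma_I)_I,\qquad \sigma_I\in\Sigma_I,$$
where $\Sigma_I$ comes from Lemma 1. Each $q$ is regular, because a finite field tensored with $\overline{\mathbb F}_p$ has no nonzero nilpotents.

For $k'\le k$, let $q^{[k']}$ consist of the first $k'$ forms of $q$, with the last $k-k'$ variables set to zero. We require:

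$(*)$ For each map $q'$ of an earlier configuration of the epoch, of size $k'$, the map $q'+q^{[k']}$ is regular.

Choose the scalars successively and uniformly at random. The resultant of $q'+q^{[k']}$ is a polynomial in the new scalar $\lambda$, of degree at most $L2^L$, and is nonzero at $\lambda=0$. Thus $(*)$ fails with probability at most $2L\cdot9^L\cdot L2^L/(p-1)<1$. So we may fix scalars satisfying $(*)$ throughout.

*The sets.* The set of a configuration consists of the vectors whose $i$th slot is $(q(\alpha)_i,\alpha_i)$, as $q$ and $\alpha$ vary. List the configurations of all epochs in order. Let $X_u$ be the product of the final sets of all preceding epochs with the set of the $u$th configuration. Property (X1) is immediate, and (X2) follows from Lemma 1.

For (X4), count one epoch at a time. Where the two configurations coincide, Lemma 1 gives a factor of at most $18$ per block. In epochs beyond slot $l$, the free coordinates are fixed, leaving at most three choices per block. At most one epoch remains, with distinct configurations of sizes $k'\le k$. There, each of at most $9^k$ pairs $(q,q')$ gives a system with leading part $q'+q^{[k']}$, and hence at most $2^{k'}$ solutions.

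For (X3), suppose that $u$ belongs to epoch $E$. Each of the two sets has at most $2E$ blocks. A common block contributes at most $18$: each choice of coefficients gives one quadratic equation over that block's field, with nonzero leading coefficient by Lemma 1 or $(*)$.

If a merge took place, each choice of coefficients gives $c+1\le b$ quadratic equations in $c+1$ variables over $K$ on the merged block. Their leading part is regular over $K$. Indeed, when viewed over $\mathbb F_p$ and extended to $\overline{\mathbb F}_p$, it becomes the direct product of its conjugates, and this product is regular by $(*)$. So the merged block contributes at most $27\cdot2^b=O(1)$. The total is $O(18^{2E})=O(b^{E/10})=O(m^{0.1})$. ∎

## 3. Controlling carries

Put
$$B_i=100i^6+1,\qquad \Gamma_m=\prod_{i\le m}(\mathbb Z/B_i\mathbb Z)^2,\qquad \gamma_m=|\Gamma_m|=e^{O(m\log 2m)}.$$
For $z,w\in\mathbb Z^{2m}$, write $z\sim w$ if they have the same image in $\Gamma_m$. For a function $f$ on $\mathbb Z^{2m}$, let $f^+(z)$ and $f^-(z)$ be the maximum and minimum of $f(z')$ over $\|z'-z\|_\infty\le2$.

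**Proposition 3.** *For all large $m$ there are probability measures $\nu_m$ on $\mathbb Z^{2m}\cap\prod_j[0,2B_i)$ with the following property. Let $m'\in\{m,m+1\}$, and let $f$ be the law of $g+g'|_m$, where $g,g'$ are independent with laws $\nu_m,\nu_{m'}$. Then, for every $w\in\mathbb Z^{2m}$,*
$$\sum_{z\sim w}f^+(z)\ll\frac1{\gamma_m},\qquad \sum_{z\sim w}f^-(z)\gg\frac1{\gamma_m},\qquad \#\{z\sim w:f^+(z)>0\}\ll m^8.$$

*Proof.* **Step 1: a nearly flat convolution.** Let $Z$ be uniform on
$$\{Z\in\mathbb R^{2m}:\|Z\|_2^2\le2m,\ |Z_j|\le2i\text{ for all }j\}.$$
A uniform point of the ball has $\mathbb EZ_j^2\le1$, and $\sum_j(2i)^{-2}<5/6$. By Chebyshev's inequality, this set contains at least a sixth of the ball. Its volume is therefore $\gg(2\pi e)^m/\sqrt m$.

Define $\xi^{(m)}_j=\lfloor i^4Z_j^2\rfloor+\beta_j$, where the $\beta_j$ are independent and uniform on $\{0,\dots,10i^2-1\}$. Then $0\le\xi_j^{(m)}<14i^6$. Let $\kappa$ be the law of the sum of $\xi^{(m)}$ and an independent copy of $\xi^{(m')}|_m$, the latter built from $Z',\beta'$. With $V_m=\prod_{j\le2m}(2e\,i^4)$, we claim that
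$$\sum_z\kappa^\pm(z)\asymp1,\qquad \max\kappa\ll m^2/V_m,\qquad|\operatorname{supp}\kappa^+|\ll V_m.\tag{2}$$

For the first claim, $\kappa$ is a mixture of translates of the law $U$ of $\beta$, and $\sum_zU^\pm(z)=\prod_j(1\pm0.4/i^2)\asymp1$.

For the second, the joint density of $(Z,Z'|_m)$ is $O(m^2(2\pi e)^{-2m})$, since integrating out one slot costs a factor $O(m)$. The map $(s,t)\mapsto s^2+t^2$ sends planar Lebesgue measure to $\pi$ times Lebesgue measure on $[0,\infty)$. So the vector $\eta=(Z_j^2+Z_j'^2)_{j\le2m}$ has density $O(m^2(2e)^{-2m})$.

Given $\beta'$, prescribing the sum confines each $i^4\eta_j$ to an interval of length $10i^2+1$. Given also $Z,Z'$, it determines $\beta$. Hence
$$\max\kappa\ll m^2(2e)^{-2m}\prod_j\frac{10i^2+1}{i^4\cdot10i^2}\ll \frac{m^2}{V_m}.$$

For the third, every $z\in\operatorname{supp}\kappa^+$ has $z_j\ge-2$ and $\sum_j(z_j+3)/i^4\le4m+O(1)$. Comparing unit cubes with a simplex, the number of such $z$ is at most
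$$\frac{(4m+O(1))^{2m}}{(2m)!}\prod_ji^4\ll V_m.$$
This proves (2). Note also that $\operatorname{supp}\kappa^+$ injects into $\Gamma_m$.

**Step 2: random translates.** Let $J_m=\lceil m^3\sqrt{\gamma_m/V_m}\,\rceil$, so that $J_{m+1}\asymp m^2J_m$. Independently for each $m$, choose a list of $J_m$ independent uniform integer points of $\prod_j[0,B_i)$. Let $\nu_m$ be the law of $\xi^{(m)}$ plus an independent uniformly chosen member of this list.

Write $\tau_a$ for the points at level $m$, and $\tau'_{a'}$ for the truncated points at level $m'$. Let $\varphi:\Gamma_m\to[0,1]$ be the function induced by one of
$$cV_m\kappa^+/m^2,\qquad cV_m\kappa^-/m^2,\qquad 1_{\operatorname{supp}\kappa^+},$$
where $c$ is a small constant. Its mean $\delta$ satisfies $V_m/(m^2\gamma_m)\ll\delta\ll V_m/\gamma_m$. Thus $(J_m+J_{m'})\delta=o(1)$, while $\mu=J_mJ_{m'}\delta$ satisfies $m^4\ll\mu\ll m^8$.

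We claim that, with probability $1-e^{-\Omega(m^2)}$,
$$\mu/2\le\sum_{a,a'}\varphi(w-\tau_a-\tau'_{a'})\le2\mu\qquad\text{for all }w\in\Gamma_m.\tag{3}$$

Let $\tau$ range over the independent points involved. Since $\gamma_m$ is odd, both $\tau$ and $2\tau$ are uniform in $\Gamma_m$. By (P1), with the required probability,
$$\sum_\tau\varphi(w-\tau)\le m^2\quad\text{and}\quad\sum_\tau\varphi(w-2\tau)\le m^2\qquad\text{for all }w.$$
The second bound controls the diagonal terms of (3) when $m'=m$.

For the other terms, reveal the points one at a time. The terms completed by a new point have a deterministic conditional mean, and these means sum to $\mu-o(1)$. As long as the earlier points satisfy the first bound, the new contribution lies in $[0,2m^2]$. Apply (P3) to the centred sums, stopped when that bound fails, with $K=2m^2$ and $V=2m^2\mu$. A deviation of $\mu/4$ has probability $e^{-\Omega(m^2)}$. A union bound over $w$ proves (3).

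The failure probabilities are summable, so we can fix lists for which (3) holds for all large $m$, both $m'$ and all three $\varphi$. Since $f$ is the average of the functions $\kappa(\,\cdot-\tau_a-\tau'_{a'})$, the three cases of (3) give the three conclusions. ∎

Now set
$$R_i=B_ip_i,\qquad Q_m=\prod_{i\le m}R_i^2,\qquad \phi(z)=\sum_iQ_{i-1}(z_{2i-1}+R_iz_{2i}).$$
Thus $\phi$ reads a vector as digits with radices $R_1,R_1,R_2,R_2,\dots$. We have $\log R_m\asymp m^{24}$ and $\log Q_m\asymp m^{25}$.

Identify $\mathbb F_p$ with $\{0,\dots,p-1\}$, and write $ps=(p_is_j)_j$ and $Bc=(B_ic_j)_j$. Adding two vectors from $G_l$ produces no carries, so:

**(D)** For $x,x'\in G_l$, the residue of $\phi(x)+\phi(x')$ modulo $Q_l$ determines $x+x'$.

Let $v\in\{u-1,u\}$, $m=m_u$ and $l=m_v$. Let $f$ be the law in Proposition 3 for $\nu_l$ and $\nu_m$. A *low solution* for $n$ is a triple $(\bar x,x',s)\in X_u|_l\times X_v\times\operatorname{supp}f$ such that
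$$\phi(\bar x+x'+ps)\equiv n\pmod{Q_l},$$
where the vectors are added over $\mathbb Z$.

**Lemma 4.** *Every $n$ has $O(m^{8.1})$ low solutions, and the sum of $f(s)$ over them is $O(m^{0.1}/\gamma_l)$. If $v=u$, the sum of $f(s)$ over the distinct vectors $s$ that occur is $\gg1/\gamma_m$.*

*Proof.* Let $n_j$ be the digits of $n\bmod Q_l$, and put $w_j=\lfloor n_j/p_i\rfloor$. A low solution has carries $c_0=0$ and $0\le c_j\le4$ with
$$\bar x_j+x'_j+p_is_j+c_{j-1}=n_j+c_jR_i.\tag{4}$$
It follows that $s-(w+Bc)\in\{-2,-1,0\}^{2l}$, so $0<f(s)\le f^+(w+Bc)$. Given $c$, equation (4) determines $\bar x+x'$ in $G_l$. By (X3), there are $O(m^{0.1})$ choices of $(\bar x,x')$, and each determines $s$. Proposition 3 gives both upper bounds.

Now let $v=u$, and take any $c$ with $f^-(w+Bc)>0$. Then $0\le c_j\le3$. By (X2), choose $\bar x,x'$ with $\bar x_j+x'_j\equiv n_j-c_{j-1}\pmod{p_i}$ for all $j$, and define $s$ by (4). Again $s-(w+Bc)\in\{-2,-1,0\}^{2l}$. Thus $f(s)\ge f^-(w+Bc)$, and distinct $c$ give distinct $s$. Proposition 3 gives the lower bound. ∎

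## 4. The construction

We call the index $u$ a *stage*, and use only stages $u\ge u_0$ for a large constant $u_0$. Throughout, $m=m_u$ and $l=m_v$. Put
$$F_m=m^{24.1},\qquad H_m=2^{m^{15}}.$$
For large $m$, both $F_m\gamma_m$ and $10H_m$ are less than $R_m$.

If $u_1,\dots,u_1+k-1$ are the stages with $m$ slots, set
$$N_{u_1+t}=Q_{m+10}(Q_{m+11}/Q_{m+10})^{t/k}\qquad(0\le t<k).$$
By (X1),
$$Q_{m+10}\le N_u<N_{u+1}\le Q_{m+11},\qquad \log(N_{u+1}/N_u)\gg m^{24}/\log m.\tag{5}$$

A *label* of stage $u$ is a triple $\omega=(u,g,y)$ with $g\in\operatorname{supp}\nu_m$, $y\in\mathbb Z$ and $N_u\le Q_my\le3N_{u+1}$. Its *height* is $y$. Note that $y\ge R_{m+1}^{20}$.

Make all the following choices independently.

* Select each label with probability $\nu_m(g)\sqrt{F_m\gamma_m/y}$.
* For each stage, choose uniformly random functions $h_u^1$ on $G_{m-1}$ and $h_u^2$ on $\mathbb F_{p_m}^2$, with values in $\{0,\dots,H_m-1\}$.

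For $x\in X_u$ with last slot $x^*$, put $h_u(x)=h_u^1(x|_{m-1})+h_u^2(x^*)$ and
$$a(\omega,x)=\phi(x+pg)+Q_m(y+h_u(x)).$$
Let $A_u$ consist of all $a(\omega,x)$ with $x\in X_u$ and $\omega$ a selected label of stage $u$. We have
$$Q_my\le a(\omega,x)\le Q_m(y+3H_m),\qquad A_u\subseteq[N_u,4N_{u+1}].\tag{6}$$
Write $A_{<u}$ and $A_{\le u}$ for the corresponding unions of stages.

For $v\le u$, let $\mathcal E_{u,v}(n)$ be the graph joining labels $\omega=(u,g,y)$ and $\omega'=(v,g',y')$ whenever
$$a(\omega,x)+a(\omega',x')=n\tag{7}$$
for some $x\in X_u$ and $x'\in X_v$. The graph is empty unless $0\le n\le8N_{u+1}=e^{O(m^{25})}$. Every edge satisfies
$$n-6Q_mH_m\le Q_my+Q_ly'\le n.\tag{8}$$

Call an event at stage $u$ *likely* if it fails with probability $O(e^{-m})$.

**Lemma 5.** *It is likely that every interval of $R_{m+1}^3$ consecutive heights contains $O(1)$ selected labels of stage $u$.*

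*Proof.* The expected number in one interval is at most
$$R_{m+1}^3\sqrt{F_m\gamma_m}\,R_{m+1}^{-10}\le R_{m+1}^{-6}=e^{-\Omega(m^{24})}.\tag{9}$$
There are $e^{O(m^{24})}$ relevant intervals. Apply the second part of (P1) with a large constant $t$. ∎

## 5. Equal and adjacent stages

In this section, fix all the functions $h$ arbitrarily, and let $v\in\{u-1,u\}$.

**Lemma 6.** *As $n$ varies, there are only $e^{O(m^{24})}$ distinct graphs $\mathcal E_{u,v}(n)$.*

*Proof.* A solution of (7) gives a low solution $(x|_l,x',g|_l+g')$. Let $c$ be its final carry in (4). If $m=l$, equation (7) becomes
$$c+y+h_u(x)+y'+h_v(x')=\lfloor n/Q_l\rfloor.$$
If $m=l+1$, let $(z_1,z_2)$ be the last slot of $x+pg$. Then (7) becomes
$$c+z_1+R_mz_2+R_m^2\bigl(y+h_u^1(x|_l)+h_u^2(x^*)\bigr)+y'+h_v(x')=\lfloor n/Q_l\rfloor.$$
Here $x^*$ ranges over $X^*$ independently of $x|_l$, by (X1).

The graph is therefore determined by $\lfloor n/Q_l\rfloor$ together with one record for each low solution $(\bar x,x',s)$. The record consists of $s$, $c$, $h_v(x')$, and either $h_u(\bar x)$ or $h_u^1(\bar x)$, according to the case.

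There are $e^{O(m^{24})}$ relevant values of $\lfloor n/Q_l\rfloor$. There are $O(m^{8.1})$ records by Lemma 4, and each has $e^{O(m^{15})}$ possible values. ∎

**Lemma 7.** *It is likely that $A_u+A_u$ contains every integer in $[4N_u,4N_{u+1}]$.*

*Proof.* Fix such an $n$. For each $s$ occurring in a low solution, fix one low solution $(x,x',s)$. Take any $g,g'\in\operatorname{supp}\nu_m$ with $g+g'=s$, and any integer $y\in[n/(3Q_m),\,2n/(5Q_m)]$. Equation (7) determines an integer $y'$, which lies in $[n/(2Q_m),\,2n/(3Q_m)]$ by (8).

Both heights are admissible, and we obtain distinct non-loop edges of $\mathcal E_{u,u}(n)$. There are $\gg n/Q_m$ choices of $y$, and each edge is selected with probability at least $\nu_m(g)\nu_m(g')F_m\gamma_mQ_m/n$. By Lemma 4, the expected number of selected edges is
$$\gg F_m\gamma_m\sum_sf(s)\gg m^{24.1}.$$

By (8) and (9), the selection probabilities in each neighbourhood sum to at most $1/2$. So (P2) shows that no edge is selected with probability at most $e^{-\Omega(m^{24.1})}$. Take a union bound over the graphs in Lemma 6. ∎

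**Lemma 8.** *It is likely that every $n$ has $O(m^{24.2})$ representations in $A_u+A_v$.*

*Proof.* Put $T=Q_m/Q_l$. Fix a low solution, compatible vectors $g,g'$, and, if $m>l$, the last slot $x^*$. Then (7) fixes $Ty+y'$, say as $T\theta$. Since $y\ge1$ and $y'\ge T$,
$$\sum (yy')^{-1/2}\le T^{-1/2}\sum_{1\le y\le\theta-1}\bigl(y(\theta-y)\bigr)^{-1/2}\ll T^{-1/2}.$$
When $m>l$, there are at most $3p_m$ choices of $x^*$, and $p_mT^{-1/2}\sqrt{\gamma_m\gamma_l}=\gamma_l$. In both cases, Lemma 4 bounds the expected number of selected non-loop edges by
$$O\Bigl(F_m\gamma_l\sum_{\text{low solutions}}f(s)\Bigr)=O(m^{24.2}).$$
By (P2) and Lemma 6, it is likely that all selected matchings in all these graphs have size $O(m^{24.2})$.

By (8) and Lemma 5 at stages $u$ and $v$, it is likely that each selected subgraph has bounded degree and boundedly many loops. It then has $O(m^{24.2})$ edges.

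It remains to count representations rather than edges. Give an edge weight equal to the number of representations $n=a+a'$ that it produces, with the two labels in a fixed order. By (D) and (X3), the weights are at most $D=O(m^{0.1})$. The records in Lemma 6, listed with multiplicity, determine these weights, so there are still only $e^{O(m^{24})}$ weighted graphs. The expectation computed above counted every solution of (7). It therefore also bounds the expected total weight of selected non-loop edges by $O(m^{24.2})$.

Divide the edges into classes with weights in $[W,2W)$, where $W\le D$ is a power of two. In one class, the expected number of selected non-loop edges is $O(m^{24.2}/W)$, and $m^{24.2}/W\gg m^{24.1}$. The same matching argument shows that the class contributes $O(m^{24.2})$ to the total weight. To avoid a loss from summing over classes, let $\mu_W$ be the expected number of selected non-loop edges in the class, and apply (P2) with $t=\lceil e^2\mu_W+m^{24.1}\rceil$. The failure probability is at most $e^{-m^{24.1}}$, which permits a union bound over all weighted graphs and classes. The total selected weight is then
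$$O\Bigl(D+\sum_W W(\mu_W+m^{24.1})\Bigr)=O(m^{24.2}).\qquad∎$$

## 6. Distant stages

We first show that one translate of the stage-$u$ pattern produces few representations with all earlier stages together.

**Lemma 9.** *It is likely that, for every $n\le8N_{u+1}$,*
$$\#\{x\in X_u:\ n-\phi(x)-Q_mh_u(x)\in A_{<u}\}\le m^{22}.$$

*Proof.* Fix $n\ge0$ and write $H=H_m$. A *candidate* is a pair $(x,k)$ with $x\in X_u$, $0\le k<2H$ and $n-\phi(x)-Q_mk\in A_{<u}$. We first bound the number of candidates, conditioning on the functions $h_v$ for $v<u$.

For an earlier label $\omega'=(v,g',y')$, let $W(\omega')$ count the triples $(x,k,x')$ satisfying
$$\phi(x)+Q_mk+a(\omega',x')=n.\tag{10}$$
The number of candidates is at most the sum of $W$ over the selected labels. Given $v$ and $g'$, (D) shows that (10) determines $x|_l+x'$.

*Maximum weight.* If $l<m$, then by (6), $\phi(x)+Q_mk$ lies in an interval of length $3Q_lH_l<Q_lR_{l+1}$. Hence the tuple of free coordinates in slots $l+1,\dots,m$ has at most two values. If $l=m$, this tuple is empty. Since $(x,x')$ determines $k$, (X4) gives $W(\omega')\le2\cdot18^m$.

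*Expected weight.* Fix $v,g'$ and a dyadic range $Y\le y'<2Y$ containing admissible heights. By (6) and (10), the integer $\lfloor(\phi(x)+Q_mk)/Q_l\rfloor$ lies among $M=4Y$ consecutive integers. We claim that $k$ and the free coordinates in slots $l+1,\dots,m$ together take at most $3\sqrt{HM}$ values.

Let $i\in[l,m]$ be maximal with $Q_i/Q_l\le M$, and put $\theta=MQ_l/Q_i\ge1$. The free coordinates in slots $l+1,\dots,i$ take at most $\sqrt{Q_i/Q_l}$ values. There are two cases for the rest.

* If $i<m$, then $\theta<R_{i+1}^2$. The remaining free coordinates and $k$ are determined by $\lfloor(\phi(x)+Q_mk)/(Q_iR_{i+1})\rfloor$. This takes at most $\theta/R_{i+1}+2\le3\sqrt\theta$ values.
* If $i=m$, then $k$ takes at most $\min(2H,\theta+2)\le3\sqrt{H\theta}$ values.

This proves the claim. Each value allows at most $18^m$ pairs $(x,x')$, by (X4), and each triple determines $y'$. Multiply by the selection probability, and sum over $g'$, the at most $2m$ stages, and the $O(m^{25})$ dyadic ranges. The expected selected weight is
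$$O\bigl(m^{26}18^m\sqrt{F_m\gamma_mH}\bigr)\le2^{m^2}\sqrt H.$$
Apply (P1) to the weights divided by $2^{m^2}$. There are more than $H^{2/3}$ candidates with probability at most $2^{-\sqrt H}$. So it is likely that every $n\le 8N_{u+1}$ has at most $H^{2/3}$ candidates.

*Revealing $h_u$.* The function $h_u$ is independent of the candidates. Put $t=m^{11}$. If more than $t^2$ candidates satisfy $h_u(x)=k$, then some $t$ of them have distinct truncations $x|_{m-1}$, or some $t$ have distinct last slots. Any $t$ candidates of either kind all satisfy $h_u(x)=k$ with probability at most $H^{-t}$. The failure probability is therefore at most
$$2H^{2t/3}H^{-t}=2\cdot2^{-m^{26}/3}.$$
A union bound over the $e^{O(m^{25})}$ values of $n$ finishes the proof. ∎

**Lemma 10.** *It is likely that every $n$ has $O(m^{24})$ representations in $A_u+A_{\le u-2}$.*

*Proof.* By Lemma 9, applied to $n-\phi(pg)-Q_my$, each selected label of stage $u$ contributes at most $m^{22}$ representations. It suffices to show that only $O(m^2)$ such labels contribute. Fix the functions $h$ and consider the union of the graphs $\mathcal E_{u,v}(n)$ over $v\le u-2$.

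First consider edges with $Q_ly'<Q_m$. By (8), the heights of their stage-$u$ ends lie in a single interval of length $7H_m$. By Lemma 5, only $O(1)$ of these labels are selected.

For the remaining edges, fix $v,g,g'$ and put $T=Q_m/Q_l$. By (D) and (X4), at most $18^mp_{l+1}\cdots p_m\le18^m\sqrt T$ pairs $(x,x')$ can occur in (7). For each pair, $y'$ lies in one residue class modulo $T$ and determines $y$. Also $T\le y'\le3N_{u-1}/Q_l$ and $y\ge N_u/Q_m$. Hence
$$\sum(yy')^{-1/2}\le\sqrt{\frac{Q_m}{N_u}}\sum_{1\le k\le3N_{u-1}/Q_m}(kT)^{-1/2}\le\frac4{\sqrt T}\sqrt{\frac{N_{u-1}}{N_u}}.$$
By (5), the expected number of selected edges of this kind is
$$O\bigl(m\,18^mF_m\gamma_m\sqrt{N_{u-1}/N_u}\bigr)\le e^{-m^{23.5}}.$$
By (P2), they contain a matching of size $m^2$ with probability at most $e^{-m^{25.5}}$. It is therefore likely that this happens for no $n$.

Take a maximal matching among these selected edges. Every stage-$u$ label on such an edge is adjacent to a matched label of an earlier stage. By (8) and Lemma 5, each earlier label has $O(1)$ selected neighbours at stage $u$. So $O(m^2)$ labels contribute. ∎

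## 7. Proof of the theorem

By (X1), $\sum_ue^{-m_u}<\infty$. The Borel–Cantelli lemma gives an outcome in which the conclusions of Lemmas 7, 8 and 10 hold at all sufficiently large stages. Fix this outcome and put $A'=\bigcup_uA_u$.

By Lemma 7, $A'+A'$ contains every sufficiently large integer.

In a representation of a large $n$, let $u$ be the later of the stages of the two summands. By (6), $N_u\le n\le8N_{u+1}$. By (5), at most two stages $u$ satisfy this, and each has $m_u^{25}\asymp\log n$. Lemmas 8 and 10 now give
$$r_{A'}(n)=O\bigl((\log n)^{24.2/25}\bigr)=O\bigl((\log n)^{0.968}\bigr).$$

Finally, add a finite initial interval to $A'$ so that every nonnegative integer is represented. This increases the representation function by at most a constant. ∎
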